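\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thmsub}[equation]{Theorem}
\newtheorem{propsub}[equation]{Proposition}
\newtheorem{lemsub}[equation]{Lemma}
\newtheorem{corsub}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defnsub}[equation]{Definition}
\newtheorem{exasub}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rmksub}[equation]{Remark}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bw}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Jac}{Jac}
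\DeclareMathOperator{\Pic}{Pic}

\title[Hodge bundles along leaves and the Torelli locus]{On Hodge bundles along Oort's leaves\\ and the Torelli locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Oort showed that each Newton stratum of the Siegel modular variety in characteristic $p$ is foliated by central leaves and by isogeny leaves. We prove that along either kind of leaf, the Newton polygon constrains the Harder--Narasimhan slopes of the Hodge bundle. As an application, for every prime $p$ only finitely many curves of genus $g$ share a given $p$-divisible group, provided that its part of slope $>1/2$ has dimension less than $(g-1)/12$. We also prove a characteristic $p$ form of Xiao's bound $(5g+1)/6$ for the fixed part of a family of Jacobians. The literal bound fails in characteristic $p$, and it is restored by weighting the fixed part by its Newton polygon.
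\end{abstract}
\keywords{Central leaves, isogeny leaves, Hodge bundle, Torelli locus}
\subjclass[2020]{14H10, 14K10, 14L05, 14G17}
\maketitle
\tableofcontents

\section{Introduction}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $\cA_g$ be the moduli space of principally polarised abelian varieties of dimension $g$ over $k$. Oort \cite{Oor04} constructed two subvarieties through each point of $\cA_g$. Along the \emph{central leaf} the $p$-divisible group is geometrically constant, and along the \emph{isogeny leaf} the abelian variety is constant up to isogeny. Up to finite morphisms, each component of a Newton stratum is a product of two such leaves.

Little is known about how the Torelli locus meets these subvarieties once their codimension exceeds $3g-3$. For Newton strata this problem was raised by Oort \cite{Oor05}; see \cite{Pri25} for a survey. For leaves it amounts to two questions. Can a curve move while the $p$-divisible group of its Jacobian stays fixed? Can it move while its Jacobian, or a large factor of it, stays in one isogeny class?

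For abelian varieties the answers are known: central leaves are finite only in the supersingular stratum, and isogeny leaves are finite only when the $p$-rank is at least $g-1$; \emph{cf.} \cite{Oor04,Oor09}. For complex curves, Xiao \cite{Xia87} proved that the fixed part of a non-isotrivial family of Jacobians has dimension at most $(5g+1)/6$ (see \cite{BGN18} for later work). This is false in characteristic $p$, as Moret-Bailly \cite{MB81} found pencils of genus~$2$ curves whose Jacobians are all isogenous.

In this paper we show that both questions have a negative answer over a range of Newton polygons that grows linearly with $g$ and does not depend on $p$. For a $p$-divisible group $Y$ with slopes $\nu_1\le\nu_2\le\cdots$, counted with multiplicity and normalised so that $\mu_{p^\infty}$ has slope $1$, we set
\[
d^+(Y):=\sum_{\nu_i>1/2}\nu_i,\qquad \delta(Y):=\sum_i\bigl|\nu_i-\tfrac12\bigr|.
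\]
So $d^+(Y)$ is the dimension of the part of $Y$ of slope $>1/2$. We use the same notation for an abelian variety $B$. Both invariants equal $\dim B$ if $B$ is ordinary, and both vanish if $B$ is supersingular.

By a \emph{family of curves} we mean a stable curve with smooth generic fibre over a smooth projective connected curve over $k$. The Newton polygon of a semi-abelian variety of toric rank $t$ is that of its abelian part, with $t$ slopes $0$ and $t$ slopes $1$ added. This applies in particular to Jacobians of stable curves.

\begin{thm}\label{thm:main}
Let $g\ge2$.
\begin{enumerate}
\item\label{main:central} (Corollary~\ref{cor:central}) Let $Y$ be a $p$-divisible group over $k$ with $d^+(Y)<(g-1)/12$. Then up to isomorphism, only finitely many smooth projective curves $C$ of genus $g$ over $k$ satisfy $\Jac(C)[p^\infty]\cong Y$.
\item\label{main:Xiao} (Theorem~\ref{thm:curves}) If an abelian variety $B$ over $k$ is an isogeny factor of the geometric generic Jacobian of a non-isotrivial family of curves of genus $g$, then $\delta(B)\le(5g+1)/6$.
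\item\label{main:break} (Theorem~\ref{thm:curves}) If $(h,d)$ is a break point of the Newton polygon of every fibre of such a family, then $h-2d\le(5g+1)/6$. In particular, if the $p$-rank is constant then it is at most $(5g+1)/6$.
\end{enumerate}
\end{thm}

The hypothesis of (\ref{main:central}) holds whenever more than $(11g+1)/6$ of the $2g$ slopes equal $1/2$. The leaves in question can be large. If the $p$-rank is $f$ and the remaining $2(g-f)$ slopes are $1/2$, they have dimension $fg-f(f-1)/2$, which is quadratic in $g$ at the top of our range. The constant $1/12$ cannot be replaced by any number greater than $1/3$ (Example~\ref{exa:third}). We do not determine its optimal value, nor do we decide when the finite set in (\ref{main:central}) is empty.

Let us compare this with earlier work. The bounds of Ekedahl \cite{Eke87} and Re \cite{Re01} exclude curves of large $a$-number when $g$ is large relative to $p$. They do not apply to a general leaf, whose $a$-number is at most $1$. Urbanik and Yang \cite{UY26} showed that for $g\ge16$, the positive-dimensional families of supersingular curves, taken over all primes, are not Zariski dense in the moduli space over $\mathbb Z$. Their statement allows an exceptional closed subset, and hence finitely many exceptional primes. Tsuzuki \cite{Tsu21} used constancy of Newton polygons to prove that smooth families of curves over abelian varieties are isotrivial. We are not aware of an earlier result of the form (\ref{main:central}) or (\ref{main:break}), or of a version of (\ref{main:Xiao}) that allows an arbitrary Newton polygon.

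Theorem~\ref{thm:main} is deduced from a statement on abelian varieties. Let $A$ be a semi-abelian scheme over a smooth projective connected curve $T$, whose generic fibre is a principally polarised abelian variety of dimension $g$. Let $\EE$ be its Hodge bundle. We allow subbundles of $\EE$ to be defined over finite covers of $T$, and normalise degrees accordingly.

\begin{thm}\label{thm:Hodge}
In this setting, we have the following.
\begin{enumerate}
\item (Theorems~\ref{thm:central} and~\ref{thm:signs}) Assume that the geometric generic $p$-divisible group comes from a $p$-divisible group $Y$ over $k$. Then $\EE$ has a subbundle of rank $d^+(Y)$ and degree at least $\frac12\deg\EE$. Furthermore, if the largest slope $\nu$ of $Y$ has multiplicity $m$, then at least $\nu m$ of the strong Harder--Narasimhan slopes of $\EE$ are $\ge0$, and at least $(1-\nu)m$ of them are $\le0$.
\item (Theorem~\ref{thm:isogeny}) Assume that an abelian variety $B$ over $k$ is an isogeny factor of the geometric generic fibre. Then $\EE$ has two subbundles whose ranks add up to $g-\delta(B)$ and whose degrees add up to at least $\deg\EE$.
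\end{enumerate}
\end{thm}

When $Y$ is ordinary, the assertion on signs says that $\EE$ is nef, which is a theorem of R\"ossler \cite{Ros15}. For the failure of nefness in general, see \cite{MB81,Che26}.

Let us say a few words on the proof. Theorem~\ref{thm:Hodge} concentrates the degree of $\EE$ in subbundles of small rank, whereas Xiao's argument shows that the Hodge bundle of a family of curves cannot be very unbalanced. Slope inequalities have been used in a similar way to exclude Shimura curves from the complex Torelli locus; \emph{cf.} \cite{LZ13}. The difficulty lies at the points of $T$ where the family leaves the central leaf, since the Newton polygon jumps there and the slope filtration degenerates. We control these points by the following statement.

\begin{prop}[Proposition~\ref{prop:top}]
Let $M$ be the Dieudonn\'e module of the geometric generic fibre of $A$. If a vector of $\bw^hM$ has the largest possible slope and is constant in the sense of Definition~\ref{def:constant}, then it has no pole at any point of $T$.
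\end{prop}

This is an elementary relative of the reverse slope filtration of de Jong \cite{dJ98}; compare also \cite[Lemma~4.26]{BMS18}. As in the work of Katz \cite{Kat79}, exterior powers give access to the slopes that are not extreme. Along a central leaf we apply the proposition to a decomposable vector of $\bw^gM$ whose slope $1/2$ factors are transverse to the Hodge filtration.

In \S\ref{sec:prelim} we fix notation and attach a polarised $p$-divisible group to each place, including those of bad reduction. In \S\ref{sec:integral} we construct vectors without poles and turn them into inequalities of degrees. We prove Theorem~\ref{thm:Hodge} in \S\ref{sec:Hodge} and Theorem~\ref{thm:main} in \S\ref{sec:Torelli}.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Review of Dieudonn\'e modules}
Let $R$ be a perfect valuation ring of characteristic $p$, possibly a field, and let $\sigma$ be the Frobenius of $W(R)$. For a $p$-divisible group $\cX$ over $R$, let $M(\cX)$ denote the value of its contravariant Dieudonn\'e crystal on $W(R)$. We use the following standard properties; \emph{cf.} \cite[\S\S3.3, 5.3]{BBM82}.

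The module $M=M(\cX)$ is finite free over $W(R)$, and its formation commutes with base change. It carries a $\sigma$-linear operator $F$ and a $\sigma^{-1}$-linear operator $V$ with $FV=VF=p$. The module $\omega_\cX$ of invariant differentials is the direct summand $VM/pM$ of $M/pM$. A principal polarisation gives a perfect skew-symmetric pairing on $M$ with $\langle Fx,Fy\rangle=p\,\sigma\langle x,y\rangle$, for which $\omega_\cX$ is its own annihilator in $M/pM$.

Slopes are those of $F$ unless we say otherwise. We also write $F$ and $V$ for the induced operators on $\bw^hM$. As $FV=p^h$ there, the isoclinic summand of largest slope is the one on which $V$ has the smallest slope.

\begin{lemsub}\label{lem:sub}
Assume that $R$ is an algebraically closed field. Let $N'\subset M[\frac1p]$ be a sub-isocrystal whose slopes add up to $d$, and set $M':=M\cap N'$. Then the maps $M'/pM'\to M/pM$ and $M'/VM'\to M/VM$ are injective, and $(M'/pM')\cap\omega_\cX=VM'/pM'$ has dimension $d$.
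\end{lemsub}
\begin{proof}
Since $pN'=VN'=N'$, we have $M'\cap pM=pM'$ and $M'\cap VM=VM'$. The length of $VM'/pM'$ equals that of $M'/FM'$, which is $d$.
\end{proof}

\subsection{Places and degrees}\label{subsec:setting}
From now on, $T$ is a smooth projective connected curve over $k$, and $\Omega$ is an algebraic closure of its function field $K$. We fix a semi-abelian scheme $A$ over $T$ whose generic fibre is a principally polarised abelian variety of dimension $g$, and we let $\EE$ be its bundle of invariant differentials. We set
\[
X:=A_\Omega[p^\infty],\quad M:=M(X),\quad N:=M[\tfrac1p],\quad H:=M/pM,\quad E:=VM/pM.
\]
So $E$ is the geometric generic fibre of $\EE$.

A \emph{cover} of $T$ is its normalisation $T'$ in a finite, possibly inseparable, extension $K'\subset\Omega$ of $K$. Any subspace $E'\subset E$ is the fibre of a subbundle $\EE'$ of $\EE_{T'}$ for some cover $T'$. We call $\EE'$ a subbundle of $\EE$, and write $\deg\EE'$ for its degree divided by $[K':K]$.

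By \cite[Theorem~2.7]{Lan04}, there is a Frobenius pull-back of $\EE$ whose Harder--Narasimhan quotients are strongly semistable, and these remain semistable on every further cover. Their normalised slopes, counted with multiplicity, are the $g$ \emph{strong Harder--Narasimhan slopes} of $\EE$.

A \emph{place} is a non-trivial real valuation $v$ of $\Omega$ that is trivial on $k$. Let $\Omega_v$ be the completion, which is algebraically closed. Let $\cO_v$ be its valuation ring, whose residue field is $k$. The place $v$ lies over a closed point of $T$, and we write $\EE_v$ for the pull-back of $\EE$ to $\cO_v$. A rational section of a vector bundle on a cover is regular if and only if it is integral at every place.

Each element of $W(\Omega_v)$ has a unique expansion $\sum_{i\ge0}p^i[y_i]$, and it lies in $W(\cO_v)$ exactly when all the $y_i$ lie in $\cO_v$. In particular,
\begin{equation}\label{eqn:Gauss}
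W(\cO_v)[\tfrac1p]\cap W(\Omega_v)=W(\cO_v).
\end{equation}

\subsection{Review of semi-abelian degenerations}
Although $A$ may have bad reduction, its $p$-divisible group extends over each $\cO_v$.

\begin{lemsub}\label{lem:model}
For each place $v$, the principally polarised $p$-divisible group $X_{\Omega_v}$ extends to a principally polarised $p$-divisible group $\cX_v$ over $\cO_v$ with the following properties.
\begin{enumerate}
\item\label{model:prod} We have $\cX_v=\cX_v^{\mathrm f}\times(\Qp/\Zp)^t$, where $\cX_v^{\mathrm f}[p^n]$ is the finite part of $A_{\cO_v}[p^n]$.
\item We have $\omega_{\cX_v}=\EE_v$ as lattices in $E\otimes\Omega_v$.
\item The special fibres of $\cX_v$ and $A_{\cO_v}$ have the same Newton polygon.
\end{enumerate}
\end{lemsub}
\begin{proof}
Let $0\to S\to G\to D\to0$ be the base change to $\cO_v$ of the Raynaud extension of $A$, where $S$ is a split torus of rank $t$ and $D$ is an abelian scheme. We recall the following from \cite[Expos\'e~IX, \S\S5, 7]{SGA7} and \cite[Chapters~II, III]{FC90}. The group $G[p^n]$ is the finite part of $A_{\cO_v}[p^n]$, and so $\omega_G=\EE_v$. Inside $X_{\Omega_v}$, the subgroup $G[p^\infty]_{\Omega_v}$ is the annihilator of $S[p^\infty]_{\Omega_v}$. The induced pairing on $D[p^\infty]_{\Omega_v}$ comes from a principal polarisation of $D$.

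The surjection $G[p^\infty]^\vee\to S[p^\infty]^\vee\cong(\Qp/\Zp)^t$ has a section, because a finite $\cO_v$-scheme has the same points over $\cO_v$ as over the algebraically closed field $\Omega_v$. We may therefore choose a splitting $G[p^\infty]=S[p^\infty]\times D[p^\infty]$ over $\cO_v$.

The pairing is perfect on $D[p^\infty]_{\Omega_v}$, so we get an orthogonal decomposition $X_{\Omega_v}=D[p^\infty]_{\Omega_v}\times Z$. The group $Z$ is self-dual of height $2t$ and contains $S[p^\infty]_{\Omega_v}$. Hence $Z=S[p^\infty]_{\Omega_v}\times(\Qp/\Zp)^t$. Its polarisation identifies each factor with the dual of the other, so it extends over $\cO_v$. Thus $\cX_v:=G[p^\infty]\times(\Qp/\Zp)^t$ has all the required properties.
\end{proof}

We fix such a group $\cX_v$ for each $v$, and set $M_v:=M(\cX_v)$ and $H_v:=M_v/pM_v$. Then $M_v\otimes W(\Omega_v)=M\otimes W(\Omega_v)$. The lattice $H_v\subset H\otimes\Omega_v$ is self-dual, and its intersection with $E\otimes\Omega_v$ is $\EE_v$.

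\section{Integral vectors}\label{sec:integral}

\subsection{Vectors of largest slope}
\begin{defnsub}\label{def:constant}
A vector $x\in\bw^hM$ is \emph{integral} if it lies in $\bw^hM_v$ for every place $v$. A vector of $\bw^hN$ is \emph{constant} if it is a $W(k)[\frac1p]$-linear combination of vectors $y$, each of which satisfies an equation $V^ny=p^ay$ with $n\ge1$ and $a\in\mathbb Z$.
\end{defnsub}

By (\ref{eqn:Gauss}), a vector $x\in\bw^hM$ is integral as soon as it lies in $(\bw^hM_v)[\frac1p]$ for every $v$. A wedge product of constant vectors is constant. If $X\cong Y_\Omega$ for a $p$-divisible group $Y$ over $k$, then every element of $M(Y)[\frac1p]$ is constant, by the Dieudonn\'e--Manin theorem over $k$.

\begin{lemsub}\label{lem:bounded}
Let $\cL$ be a finite free $W(\cO_v)$-module, and set $L:=\cL\otimes W(\Omega_v)$. Let $\Psi$ be a bijective $\sigma^n$-linear operator on $\cL[\frac1p]$, with $n\ne0$, whose slopes on $L[\frac1p]$ are all $\ge0$. Then there exists $c\ge0$ such that $p^c\Psi^m$ preserves both $L$ and $\cL$ for all $m\ge0$.
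\end{lemsub}
\begin{proof}
By the Dieudonn\'e--Manin theorem, $\Psi$ preserves some $W(\Omega_v)$-lattice in $L[\frac1p]$. This gives the claim for $L$. Then $p^c\Psi^m\cL$ is contained in $\cL[\frac1p]\cap L$, which equals $\cL$ by (\ref{eqn:Gauss}).
\end{proof}

\begin{propsub}\label{prop:top}
Let $x\in\bw^hM$ be a constant vector lying in the isoclinic summand of $\bw^hN$ of largest slope. Then $x$ is integral.
\end{propsub}
\begin{proof}
We fix a place $v$, and set $\cL:=\bw^hM_v$ and $L:=\cL\otimes W(\Omega_v)$. It suffices to show that $x\in\cL[\frac1p]$. Each solution of $V^ny=p^ay$ lies in a single isoclinic summand, and $W(k)\subset W(\cO_v)$. So we may assume that $x\in L$ is fixed by $\Psi:=p^{-a}V^n$, where $a/n$ is the smallest slope of $V$ on $\bw^hN$. The operator $\Psi$ is $\sigma^{-n}$-linear with slopes $\ge0$. Let $c$ be as in Lemma~\ref{lem:bounded}.

Given $r\ge1$, we choose a non-zero $\varpi\in\cO_v$ such that $[\varpi]x\in\cL+p^rL$. Applying $p^c\Psi^m$, we get
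\[
[\varpi^{p^{-nm}}]\,p^cx\in\cL+p^rL\qquad\text{for all }m\ge0.
\]
Let $\sum_ip^i[y_i]$ be a coordinate of $p^cx$ in a basis of $\cL$. Then the above says that $v(y_i)\ge-p^{-nm}v(\varpi)$ for $i<r$. Letting $m\to\infty$, we find $y_i\in\cO_v$ for $i<r$. As $r$ was arbitrary, $p^cx\in\cL$.
\end{proof}

\subsection{Fixed parts and common break points}
For a sub-isocrystal $N'\subset N$ of dimension $h$, we say that $N'$ \emph{has integral determinant} if the rank one module $\bw^h(M\cap N')$ is generated by an integral vector.

\begin{propsub}\label{prop:fixed}
Let $B$ be an abelian variety over $k$, and let $\phi:A_\Omega\to B_\Omega$ be a surjective homomorphism. Let $P$ be a sub-isocrystal of $M(B[p^\infty])[\frac1p]$. Then the sub-isocrystal $N'\subset N$ spanned by $\phi^*P$ has integral determinant.
\end{propsub}
\begin{proof}
The map $\phi$ is defined over the function field of a cover $T'$, and it extends to $A_{T'}\to B\times T'$ by the N\'eron property of abelian schemes. So for each place $v$, the induced map $X_{\Omega_v}\to B[p^\infty]_{\Omega_v}$ extends over $\cO_v$ on the factor $\cX_v^{\mathrm f}$ in Lemma~\ref{lem:model}(\ref{model:prod}). It also extends on the factor $(\Qp/\Zp)^t$, where it is given by torsion points of $B$. Hence $\phi^*P\subset M_v[\frac1p]$.

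Since $\phi$ is surjective, $\phi^*$ takes a basis of $P$ to a basis of $N'$. The wedge product of this basis, multiplied by a suitable power of $p$, generates $\bw^h(M\cap N')$ and lies in $(\bw^hM_v)[\frac1p]$ for every $v$.
\end{proof}

The next proposition is an instance of Dwork's trick; \emph{cf.} \cite{Kat79}.

\begin{propsub}\label{prop:break}
Let $(h,d)$ be a break point of the Newton polygon of $X$ which lies on the Newton polygon of every closed fibre of $A$. Then the sub-isocrystal $N'\subset N$ formed by the $h$ smallest slopes has integral determinant.
\end{propsub}
\begin{proof}
The operator $\Phi:=p^{-d}F$ on $\bw^hN$ has slopes $\ge0$, and its slope $0$ part is the line $\bw^hN'$. We choose a generator $u$ of $\bw^h(M\cap N')$ fixed by $\Phi$. For a place $v$, we set $\cL:=\bw^hM_v$. The fixed vectors of $\Phi$ over $\Omega_v$ form the line $\Qp u$, so it suffices to find a non-zero fixed vector in $\cL$.

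Let $c$ be as in Lemma~\ref{lem:bounded} for $\Phi$. By hypothesis $\Phi$ has a slope $0$ on the special fibre, so it fixes a non-zero vector $\bar x\in\cL\otimes W(k)$. We lift $\bar x$ to $x\in\cL$. After multiplying both by $p^d$, we may assume that $y:=\Phi x-x$ lies in $\cL$.

The coordinates of $y$ lie in the kernel of $W(\cO_v)\to W(k)$. So their images under $\sigma^m$ tend to $0$ in the $(p,[\varpi])$-adic topology, where $\varpi$ is any non-zero element of the maximal ideal of $\cO_v$. Since $p^c\Phi^m$ preserves $\cL$, it follows that $p^c\Phi^my\to0$. The ring $W(\cO_v)$ is complete for this topology, so $p^c\Phi^mx$ converges to some $z\in\cL$. By continuity $Fz=p^dz$, and $z$ reduces to $p^c\bar x\ne0$.
\end{proof}

\subsection{From integral vectors to degrees}
\begin{propsub}\label{prop:degree}
Let $U\subset H$ be a subspace of dimension $h$, and assume that the line $\bw^hU$ is spanned by the reduction of an integral vector. Set $E':=E\cap U$ and $E'':=E\cap U^\perp$. Then $\dim E''=g-h+\dim E'$, and the corresponding subbundles of $\EE$ satisfy
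\[
\deg\EE'+\deg\EE''\ge\deg\EE.
\]
\end{propsub}
\begin{proof}
As $E=E^\perp$, the pairing on $H$ induces an isomorphism $U/E'\cong(E/E'')^\vee$. This gives the dimension of $E''$, as well as an isomorphism
\[
\det U\cong\det E'\otimes\det(E/E'')^{-1}.
\]
Let $\bar u\in\det U$ be the given generator. Its image is a non-zero rational section $s$ of the line bundle $\det\EE'\otimes\det(\EE/\EE'')^{-1}$ on some cover of $T$. It suffices to show that $s$ is regular.

Let $v$ be a place. For a subspace $Q\subset H$, we set $Q_v:=(Q\otimes\Omega_v)\cap H_v$. This is a direct summand of $H_v$, because a finitely generated torsion-free $\cO_v$-module is free. The modules $E'_v$, $E''_v$ and $E_v$ are the pull-backs of $\EE'$, $\EE''$ and $\EE$. By integrality we have
\[
\bar u\in\det U_v=\det E'_v\otimes\det(U_v/E'_v).
\]
The pairing on $H_v$ takes values in $\cO_v$, so it maps $U_v/E'_v$ into $(E_v/E''_v)^\vee$. Therefore $s$ is integral at $v$.
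\end{proof}

\section{The Hodge bundle along leaves}\label{sec:Hodge}

\subsection{Central leaves}
We write $N=N_-\oplus N_0\oplus N_+$, where the summands have slopes $<1/2$, $=1/2$ and $>1/2$, respectively. We set
\[
M_+:=M\cap N_+,\qquad M_\ge:=M\cap(N_0\oplus N_+),\qquad M_0:=M_\ge/M_+,
\]
and view $M_0$ as a lattice in $N_0$. If $h_+$ denotes the rank of $M_+$, then $M_0/VM_0$ has dimension $g-h_+$. By Lemma~\ref{lem:sub}, the subspace $E_+:=VM_+/pM_+$ of $E$ has dimension $d^+(X)$. Let $\EE_+$ be the corresponding subbundle.

The following invariant measures the variation of the supersingular part, and it allows us to state a result for arbitrary families.

\begin{defnsub}\label{def:e}
Let $e(X)$ be the codimension of the subspace of $M_0/VM_0$ spanned by the images of the constant vectors in $M_0$.
\end{defnsub}

If $X\cong Y_\Omega$ for a $p$-divisible group $Y$ over $k$, then $M_0$ is the scalar extension of the analogous lattice for $Y$. So $e(X)=0$ in this case.

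\begin{thmsub}\label{thm:central}
There is a subbundle $\EE''\subset\EE$ of rank $d^+(X)+e(X)$, containing $\EE_+$, such that
\[
\deg\EE_++\deg\EE''\ge\deg\EE.
\]
In particular, if $X\cong Y_\Omega$ for a $p$-divisible group $Y$ over $k$, then $\deg\EE_+\ge\frac12\deg\EE$.
\end{thmsub}
\begin{proof}
We set $h:=g-e(X)$ and $j:=h-h_+$. We choose constant vectors $x_1,\dots,x_j\in M_0$ that are linearly independent in $M_0/VM_0$, and lift them to $\tilde x_i\in M_\ge$. Since $\Omega$ is algebraically closed, the rank one module $\bw^{h_+}M_+$ has a generator $u_+$ that $V$ multiplies by a power of $p$. As $\tilde x_i-x_i\in N_+$, we have
\[
u:=u_+\wedge\tilde x_1\wedge\dots\wedge\tilde x_j=u_+\wedge x_1\wedge\dots\wedge x_j.
\]
The first expression shows that $u\in\bw^hM$. The second shows that $u$ is constant and lies in $\det N_+\otimes\bw^jN_0$, which is the summand of $\bw^hN$ of largest slope. So $u$ is integral by Proposition~\ref{prop:top}.

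Let $U\subset H$ be spanned by $M_+/pM_+$ and the images of the $\tilde x_i$. By Lemma~\ref{lem:sub}, we have inclusions
\[
M_+/VM_+\subset M_\ge/VM_\ge\subset M/VM=H/E,
\]
and the cokernel of the first one is $M_0/VM_0$. It follows from the choice of the $x_i$ that $\dim U=h$ and $U\cap E=E_+$. Moreover, the reduction of $u$ spans $\bw^hU$. Proposition~\ref{prop:degree} now gives the inequality, with $E'':=E\cap U^\perp$ of dimension $e(X)+d^+(X)$.

Finally, $N_+$ is orthogonal to $N_0\oplus N_+$, since two isoclinic summands can pair non-trivially only if their slopes add up to $1$. Hence $E_+\subset E''$, with equality when $e(X)=0$.
\end{proof}

\begin{thmsub}\label{thm:signs}
Assume that $X\cong Y_\Omega$ for a $p$-divisible group $Y$ over $k$, whose largest slope $\nu$ has multiplicity $m$. Then on some cover of $T$, the bundle $\EE$ has $\nu m$ generically independent sections, and $\EE^\vee$ has $(1-\nu)m$ generically independent sections. In particular, at least $\nu m$ of the strong Harder--Narasimhan slopes of $\EE$ are $\ge0$, and at least $(1-\nu)m$ of them are $\le0$.
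\end{thmsub}
\begin{proof}
Let $M_1$ be the intersection of $M(Y)$ with the isoclinic summand of slope $\nu$. By Proposition~\ref{prop:top} with $h=1$, every element of $M_1$ is integral. So the images of elements of $VM_1$ in $E$ lie in $\EE_v$ for all $v$. Likewise, the images of elements of $M_1$ in $H/E=E^\vee$ lie in $\EE_v^\vee$ for all $v$. By Lemma~\ref{lem:sub}, these two sets of images span subspaces of dimension $\nu m$ and $(1-\nu)m$, respectively. The last claim follows, as a global section of a bundle lies in the step of its Harder--Narasimhan filtration with slopes $\ge0$.
\end{proof}

For example, if $Y$ has just two slopes $\nu>1-\nu$, then the first $\nu g$ strong Harder--Narasimhan slopes of $\EE$ are $\ge0$ and all the others are $\le0$.

\begin{rmksub}
The factor $\frac12$ in Theorem~\ref{thm:central} is the best one that works for all $p$. To see this, consider the non-ordinary surface in the minimal compactification of $\cA_2$, with an auxiliary level structure. It has finitely many superspecial points and finitely many boundary points. Let $T$ be the normalisation of a component of a general hyperplane section, which avoids them.

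The generic fibre has $p$-rank $1$, so $X$ comes from $k$. The Verschiebung $\EE\to\EE^{(p)}$ has constant rank $1$ and image $\EE_+^{(p)}$. Its kernel is the annihilator of the image in $\EE^{\vee(p)}$. Hence
\[
\deg\EE=p\deg\EE_+-p(\deg\EE-\deg\EE_+),
\]
that is, $\deg\EE_+=\frac{p+1}{2p}\deg\EE>0$.

On the other hand, the inequality $\deg\EE_+\ge\frac12\deg\EE$ can fail outside central leaves. For the product of a Moret-Bailly pencil with a fixed ordinary elliptic curve, $\EE_+$ is trivial and $\deg\EE>0$.
\end{rmksub}

\subsection{Isogeny leaves}
\begin{thmsub}\label{thm:isogeny}
Assume that one of the following holds.
\begin{enumerate}
\item An abelian variety $B$ over $k$ is an isogeny factor of $A_\Omega$. In this case we set $\delta:=\delta(B)$.
\item A break point $(h,d)$ of the Newton polygon of $X$ lies on the Newton polygon of every closed fibre of $A$. In this case we set $\delta:=h-2d$.
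\end{enumerate}
Then there are subbundles $\EE',\EE''\subset\EE$ whose ranks add up to $g-\delta$, such that $\deg\EE'+\deg\EE''\ge\deg\EE$.
\end{thmsub}
\begin{proof}
In the first case, let $P$ be the part of $M(B[p^\infty])[\frac1p]$ of slope $<1/2$. Let $h$ be its dimension and $d$ the sum of its slopes. By the symmetry of the Newton polygon of $B$, we have $h-2d=\delta(B)$.

So in both cases, Proposition~\ref{prop:fixed} or Proposition~\ref{prop:break} gives a sub-isocrystal $N'\subset N$ with integral determinant, of dimension $h$ and slope sum $d$, where $h-2d=\delta$. Let $U$ be the image of $M\cap N'$ in $H$. By Lemma~\ref{lem:sub}, we have $\dim U=h$ and $\dim(U\cap E)=d$. Proposition~\ref{prop:degree} then gives subbundles of ranks $d$ and $g-h+d$ with the required property.
\end{proof}

\section{Application to the Torelli locus}\label{sec:Torelli}

\subsection{Review of Xiao's slope bound}
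Let $f:\cC\to T$ be a non-isotrivial family of curves of genus $g\ge2$. We apply the notation of \S\ref{subsec:setting} to $A:=\Pic^0_{\cC/T}$. Writing $\omega:=\omega_{\cC/T}$, we have $\EE\cong f_*\omega$. We need three facts, all valid in characteristic $p$.
\begin{enumerate}
\item The line bundle $\omega$ is nef; \emph{cf.} \cite[Theorem~0.4]{Kee99}.
\item We have $\omega^2\le12\deg\EE$. Indeed, the difference is the degree on $T$ of the boundary divisor of the moduli space of stable curves; \emph{cf.} \cite[Theorem~5.10]{Mum77}.
\item We have $\deg\EE>0$. Indeed, a power of $\det\EE$ is the pull-back of an ample line bundle on the minimal compactification of $\cA_g$ \cite[Chapter~V, \S2]{FC90}, and the map from $T$ is non-constant by the Torelli theorem.
\end{enumerate}

The following lemma is due to Xiao \cite{Xia87} in characteristic $0$. We give a proof that allows inseparable covers.

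\begin{lemsub}\label{lem:Xiao}
Any subbundle $\EE'\subset\EE$ of rank $r$ satisfies $\deg\EE'\le\frac{6r}{g-1}\deg\EE$.
\end{lemsub}
\begin{proof}
We set $\mu:=\frac{6}{g-1}\deg\EE$. The formation of $\omega$ and $\EE$ commutes with base change, so we may assume that $\EE'$ is defined over $T$. If $r=1$, then $\omega\otimes f^*\EE'^{\,-1}$ has a non-zero section on the integral surface $\cC$. Intersecting its divisor with the nef class $\omega$, we get
\[
(2g-2)\deg\EE'\le\omega^2\le12\deg\EE,
\]
that is, $\deg\EE'\le\mu$.

For $r\ge2$, let $\mathbb P\to T$ be the bundle of lines in $\EE'$. Let $\xi$ be the class of $\cO(1)$ and $\eta$ the class of a fibre. The normalisation of a curve in $\mathbb P$ dominating $T$ is a cover of $T$, and it carries a line subbundle of $\EE'$. So the case $r=1$ shows that $\xi+\mu\eta$ is nef. By Kleiman's theorem, we get $0\le(\xi+\mu\eta)^r=r\mu-\deg\EE'$.
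\end{proof}

\subsection{Finiteness of Jacobians in a leaf}
\begin{thmsub}\label{thm:curves}
For a non-isotrivial family of curves of genus $g\ge2$, we have the following.
\begin{enumerate}
\item\label{curves:central} The geometric generic $p$-divisible group $X$ satisfies $2d^+(X)+e(X)\ge(g-1)/6$.
\item\label{curves:fixed} If an abelian variety $B$ over $k$ is an isogeny factor of the geometric generic Jacobian, then $\delta(B)\le(5g+1)/6$.
\item If a break point $(h,d)$ of the generic Newton polygon lies on the Newton polygon of every closed fibre, then $h-2d\le(5g+1)/6$.
\end{enumerate}
\end{thmsub}
\begin{proof}
Suppose that two subbundles of $\EE$ have total rank $r$ and total degree at least $\deg\EE$. Since $\deg\EE>0$, Lemma~\ref{lem:Xiao} gives $r\ge(g-1)/6$. By Theorem~\ref{thm:central} we may take $r=2d^+(X)+e(X)$. By Theorem~\ref{thm:isogeny} we may take $r=g-\delta(B)$ in the second case, and $r=g-(h-2d)$ in the third.
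\end{proof}

\begin{corsub}\label{cor:central}
Let $Y$ be a $p$-divisible group over $k$ with $d^+(Y)<(g-1)/12$. Then up to isomorphism, only finitely many smooth projective curves $C$ of genus $g$ over $k$ satisfy $\Jac(C)[p^\infty]\cong Y$.
\end{corsub}
\begin{proof}
Consider the moduli scheme of smooth curves of genus $g$ with full level $n$ structure, where $n\ge3$ is prime to $p$. By \cite[Theorem~2.2]{Oor04}, it has a locally closed subset whose geometric points are exactly those at which the $p$-divisible group is isomorphic to the base change of $Y$.

If this subset is infinite, then it contains an irreducible curve. By stable reduction, we obtain a non-isotrivial family of curves with $X\cong Y_\Omega$. Then $e(X)=0$, so Theorem~\ref{thm:curves}(\ref{curves:central}) gives $d^+(Y)\ge(g-1)/12$. This is a contradiction.
\end{proof}

\begin{corsub}
An isogeny leaf in $\cA_g$ whose Newton polygon has $\delta>(5g+1)/6$ contains only finitely many Jacobians of smooth curves. Furthermore, let $C$ be a smooth projective curve of genus $g\ge2$ over $k$ whose Jacobian is of CM type. If $\delta(\Jac(C))>(5g+1)/6$, then $C$ can be defined over $\Fpbar$.
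\end{corsub}
\begin{proof}
The geometric generic fibre over any irreducible curve in an isogeny leaf is isogenous to an abelian variety defined over $k$. So the first claim follows from Theorem~\ref{thm:curves}(\ref{curves:fixed}), as in the previous proof.

For the second claim, Grothendieck's theorem \cite{Oor73} gives an isogeny $\Jac(C)\to B_k$ with $B$ defined over $\Fpbar$. We spread out $C$ and this isogeny over an integral variety over $\Fpbar$. By Theorem~\ref{thm:curves}(\ref{curves:fixed}) over $\Fpbar$, the map from this variety to the moduli space of curves contracts every curve. Hence it is constant.
\end{proof}

We end with a family of cyclic covers that limits the possible improvement of Corollary~\ref{cor:central}. Its $p$-rank is a special case of the results of Bouw \cite{Bou01}, but we compute it directly.

\begin{exasub}\label{exa:third}
Let $g\ge3$ be divisible by $3$, set $m:=g+1$, and assume that $p\equiv-1\pmod m$. Consider the curves
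\[
y^m=x(x-1)(x-t).
\]
They have genus $g$. As a curve of genus $g$ has finitely many automorphisms, each isomorphism class occurs for only finitely many $t$.

A basis of regular differentials is given by $x^iy^{-j}dx$, with $0<j<m$ and $0\le i<\lfloor3j/m\rfloor$. The Cartier operator maps the eigenspace of index $j$ to that of index $m-j$. So it vanishes on the eigenspaces with $j>2m/3$, because those with $j<m/3$ are zero.

For $m/3<j<2m/3$, both eigenspaces are lines. We set $c:=(p(m-j)-j)/m$, which satisfies $c\le p-1\le3c$. The map between the two lines is non-zero exactly when the coefficient of $x^{p-1}$ in $x^c(x-1)^c(x-t)^c$ is non-zero. Up to sign, this coefficient is
\[
\sum_{a+b=3c-p+1}\binom ca\binom cb\,t^a.
\]
This is a non-zero polynomial in $t$, since $c<p$ and $0\le3c-p+1\le2c$.

There are $g/3$ such indices $j$, so the generic Jacobian has $p$-rank $g/3$ and $a$-number $2g/3$. Its geometric $p$-divisible group is therefore the product of an ordinary group and a superspecial group, and it comes from a $p$-divisible group $Y$ over $k$. Thus infinitely many curves of genus $g$ share the $p$-divisible group $Y$, and $d^+(Y)=g/3$.
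\end{exasub}

\end{document}
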